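\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\chr}{Chr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\col}{Col}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\EH}{EH}
\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\res{\mathbin{\restriction}}
\newcommand\cat{{}^\smallfrown}
\newcommand\LL{\mathbb L}
\newcommand\PP{\mathbb P}
\newcommand\TT{\mathbb T}
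\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\gch{\textsf{\textup{GCH}}}
\newcommand\transfer{\textsf{\textup{Transfer}}}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\subjclass[2020]{Primary 03E35; Secondary 03C20, 03E55, 05C63}
\title{A model for globally small ultrapowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By theorems of Laver, of Foreman, and of Eskew and Hayut, it is consistent that $\aleph_1$, that $\aleph_2$, and that every $\aleph_n$ carries a uniform ultrafilter whose ultrapower of $\omega$ has size $\aleph_1$. We show that this can happen at all infinite cardinals at once.

Starting from a huge cardinal, we construct a model of $\gch$ in which every infinite cardinal carries a uniform ultrafilter whose ultrapowers preserve all but finitely many regular cardinalities, and raise each of the remaining ones to its successor. In this model, a graph of any size whose smaller subgraphs are all countably chromatic has chromatic number at most $\aleph_1$.
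\end{abstract}
\maketitle

\section{Introduction}

Let $U$ be an ultrafilter over an infinite cardinal $\kappa$, and write $A^\kappa/U$ for the ultrapower of a set $A$. We call $U$ \emph{uniform} iff all of its members have size $\kappa$, and \emph{$\theta$-indecomposable} iff each function from $\kappa$ to $\theta$ takes fewer than $\theta$ values on some member of $U$.

The problem of determining how small a uniform ultrapower can be goes back to the first papers on ultraproducts \cite{FMS62,Kei64}. If $U$ is countably incomplete, then $\omega^\kappa/U$ has size at least $2^{\aleph_0}$. If $U$ is regular, then it has the maximal size $2^\kappa$, and in the Dodd--Jensen core model every uniform ultrafilter is regular \cite{Don88}. Small ultrapowers are a source of compactness. For instance, if $U$ is uniform, then a graph of size $\kappa$ whose smaller subgraphs are countably chromatic has chromatic number at most $|\omega^\kappa/U|$. In $L$, by contrast, such a graph may have chromatic number $\kappa$ whenever $\kappa$ is regular and not weakly compact \cite{She90}.

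\smallskip

Magidor \cite{Mag79} obtained, from a huge cardinal, a uniform ultrafilter over $\aleph_2$ whose ultrapower of $\omega$ has size at most $\aleph_2$. The value $\aleph_1$ was attained at $\kappa=\aleph_1$ by Laver \cite{Lav82}, using Woodin's dense ideal, and at $\kappa=\aleph_2$ by Foreman \cite{For98}. Eskew and Hayut \cite{EH24} put dense ideals on all successors of regular cardinals, and attained it at every $\aleph_n$. This answered, below $\aleph_\omega$, Foreman's question on the sizes of ultrapowers \cite[Question~16]{For10}. Their argument transfers an ultrafilter from a regular cardinal to its successor, so it does not pass through a singular cardinal.

At successors of singulars the known results use Prikry-type forcing. Ben-David and Magidor \cite{BM86} treated $\aleph_{\omega+1}$. Jirattikansakul, Oren and Rinot \cite{JOR} used Radin forcing to put on the successor of each singular $\lambda$ a uniform ultrafilter that is indecomposable throughout the interval $(\cf(\lambda),\lambda)$. The bound that this gives for the ultrapower of $\omega$ is $\cf(\lambda)^+$, and their theorem makes no assertion about successors of regular cardinals.

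Here we treat all cardinals in a single model, with the best possible bounds. To state the result, let $\kappa^\downarrow:=\cf(\nu)$ if $\kappa=\nu^+$, and $\kappa^\downarrow:=\cf(\kappa)$ if $\kappa$ is singular. When there are no weakly inaccessible cardinals $\le\kappa$, iterating this operation leads from $\kappa$ to $\aleph_0$ in finitely many steps. The set of cardinals visited is the \emph{trace} of $\kappa$,
$$\tr(\kappa):=\{\kappa,\kappa^\downarrow,\kappa^{\downarrow\downarrow},\ldots,\aleph_0\}.$$
For example, $\tr(\aleph_{\omega_1+2})=\{\aleph_{\omega_1+2},\aleph_{\omega_1+1},\aleph_1,\aleph_0\}$.

\begin{maintheorem}
If a huge cardinal is consistent, then there is a model of $\zfc+\gch$ with no inaccessible cardinals in which the following hold for every infinite cardinal $\kappa$.
\begin{enumerate}
\item There is a uniform ultrafilter $U$ over $\kappa$ with $|\omega^\kappa/U|=\aleph_1$, and such that, for every regular $\mu$,
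$$|\mu^\kappa/U|=\begin{cases}\mu^+,&\text{if }\mu\in\tr(\kappa);\\ \mu,&\text{otherwise.}\end{cases}$$
\item Given any nonprincipal ultrafilter $D$ over $\omega$, this $U$ may be chosen so that $\omega^\kappa/U\cong\omega^\omega/D$ and $U$ is $\mu$-indecomposable for every regular $\mu\notin\tr(\kappa)$. If $\kappa=\lambda^+$ with $\lambda$ singular, then it is in addition $\theta$-indecomposable for all cardinals $\theta\in(\cf(\lambda),\lambda)$.
\item For all cardinals $\mu\le\theta\le\kappa$ with $\mu$ regular, some uniform ultrafilter $U'$ over $\kappa$ satisfies $|\mu^\kappa/U'|=\theta^+$.
\item If $\mu$ is regular and $\mathcal G$ is a graph of size $\kappa$ all of whose smaller subgraphs have chromatic number at most $\mu$, then $\chr(\mathcal G)\le\mu^+$. If $\mu\notin\tr(\kappa)$, then $\chr(\mathcal G)\le\mu$.
\item For every regular $\mu$, the Erd\H os--Hajnal graph $\EH(\kappa,\mu)$ has chromatic number at most $\mu^+$.
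\item If $\mathcal G$ and $\mathcal H$ have size and chromatic number $\kappa$, and $\chr(\mathcal G\times\mathcal H)\le\mu$ for a regular $\mu$, then $\kappa\le\mu^+$.
\end{enumerate}
\end{maintheorem}

Clause~(1) is optimal. No smaller finite set can replace the trace (Proposition~\ref{optimal1}), and the bound $\mu^+$ cannot hold for all regular $\mu$ at the first inaccessible (Proposition~\ref{optimal2}). Clause~(4) is the global form of the theorem of Foreman and Laver \cite{FL88} on graphs of size $\aleph_2$. Its bound $\mu^+$ cannot be lowered under $\gch$, by an example of Erd\H os and Hajnal of size $\mu^{++}$ \cite{EH68}. Clause~(2) includes the ultrafilters of \cite{JOR}, though from a stronger large cardinal hypothesis.

The proof does not use Prikry or Radin forcing. It has two ingredients.

The first is a $\mu$-directed closed collapse $\LL(\mu,\kappa)$ such that an almost huge embedding lifts through an arbitrarily long closed iteration of these collapses, at the cost of a single L\'evy collapse. The idea of generically gluing together arbitrary $\mu$-closed posets comes from Shioya \cite{Shi} and from Eskew and Hayut \cite{EH24}. Building the generic for the target model by hand goes back to Woodin; see \cite{For10,Esk16}. We implement the gluing with side conditions in the style of Mitchell \cite{Mit05}, which removes the need for the uniformization forcing of \cite{EH24}.

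The second is an iteration whose ordering allows finitely many \emph{cuts}. The extension is then a common submodel of a decreasing sequence of increasingly closed extensions, and at a singular cardinal we amalgamate the generic ultrafilters found in these. Rinot, You and Yuan \cite{RYY} used a decreasing sequence of models to obtain an indecomposable ultrafilter over an inaccessible, and the quotients that arise resemble the threading posets of Cummings, Foreman and Magidor \cite{CFM01}. The cuts let us carry this out at all singular cardinals coherently.

The paper is organized as follows.
\begin{itemize}
\item In Section~\ref{prelim}, we reduce the Main Theorem to a transfer principle, and prove the two optimality statements.
\item In Section~\ref{schemes}, we define schemes, towers and the collapse $\LL(\mu,\kappa)$.
\item In Section~\ref{recover}, we show how to recover a generic for one such collapse from a generic for a later one.
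\item In Section~\ref{lifting}, we lift almost huge embeddings.
\item In Section~\ref{iteration}, we define the iteration and compute its cardinal structure.
\item In Section~\ref{final}, we verify the transfer principle in the final model.
\item In Section~\ref{concluding}, we list some questions that remain.
\end{itemize}

\section{Small ultrapowers and additional preliminaries}\label{prelim}

Regular cardinals are infinite, and $E^\kappa_\mu$ is the set of ordinals below $\kappa$ of cofinality $\mu$. Forcing notions are preorders, and $q\le p$ means that $q$ is stronger. A poset is \emph{$\mu$-closed} iff decreasing sequences of length less than $\mu$ have lower bounds, and likewise for \emph{$\mu$-directed closed}. We take $\col(\mu,\theta)$ to be the tree ${}^{<\mu}\theta$.

A \emph{projection} is an order-preserving map $\pi:\PP\to\mathbb Q$ with dense range such that for all $q\le\pi(p)$ there is $p'\le p$ with $\pi(p')\le q$. Forcing with $\PP$ then amounts to adding a generic $G$ for $\mathbb Q$ and forcing with the \emph{quotient} $\pi^{-1}[G]$.

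\begin{fact}[McAloon; see {\cite[Theorem~14.1]{Cum10}} and {\cite[\S2]{EH24}}]\label{mcaloon}
Let $\mu$ be regular and $\theta>\mu$ inaccessible. Every $\mu$-closed poset of size $\theta$ that forces $|\theta|=\mu$ is forcing equivalent to $\col(\mu,\theta)$. This applies to $\PP\times\col(\mu,\theta)$ whenever $\PP$ is $\mu$-closed of size at most $\theta$.
\end{fact}

\begin{definition}
Let $\kappa$ be an uncountable cardinal that is a successor or singular, and let $\rho:=\kappa^\downarrow$. The principle $\transfer(\kappa)$ asserts that for every uniform ultrafilter $D$ over $\rho$ there are a uniform ultrafilter $U$ over $\kappa$ and a map $\pi:\kappa\to\rho$ such that:
\begin{itemize}
\item $D=\{Z\s\rho\mid\pi^{-1}[Z]\in U\}$;
\item for every regular $\mu<\kappa$, every $f:\kappa\to\mu$ is equal modulo $U$ to $g\circ\pi$ for some $g:\rho\to\mu$.
\end{itemize}
\end{definition}

In this situation, $[g]_D\mapsto[g\circ\pi]_U$ is an isomorphism from $\mu^\rho/D$ to $\mu^\kappa/U$, with respect to any structure on $\mu$.

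\begin{lemma}\label{reduction}
Suppose that $\gch$ holds, there are no inaccessible cardinals, and $\transfer(\kappa)$ holds for every uncountable $\kappa$. Then Clauses \textup{(1)--(3)} of the Main Theorem hold.
\end{lemma}
\begin{proof}
Let $U_\omega:=D$. For uncountable $\kappa$, obtain $U_\kappa$ by applying $\transfer(\kappa)$ to $U_{\kappa^\downarrow}$. We verify (1) and (2) for $U_\kappa$ by induction on $\kappa$. Let $\mu$ be regular.

$\br$ If $\mu>\kappa$, then $\mu^\kappa=\mu$, and $U_\kappa$ is trivially $\mu$-indecomposable.

$\br$ If $\mu=\kappa$, then $|\mu^\kappa/U_\kappa|=\mu^+$, since any $\kappa$ many functions from $\kappa$ to $\kappa$ are eventually dominated by a single one.

$\br$ If $\mu<\kappa$, then every function from $\kappa$ to $\mu$ factors through $\pi$ modulo $U_\kappa$, and we appeal to the induction hypothesis at $\kappa^\downarrow$.

If $\kappa=\lambda^+$ with $\lambda$ singular and $\theta<\lambda$, then the same factorization shows that any function from $\kappa$ to $\theta$ takes at most $\cf(\lambda)$ values on a set in $U_\kappa$.

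For (3), let $E$ be a regular ultrafilter over $\theta$. Let $U'$ consist of the subsets of $\theta\times\kappa$ for which $E$-almost all vertical sections are in $U_\kappa$. Then $U'$ is uniform, and its ultrapower of $\mu$ is $(\mu^\kappa/U_\kappa)^\theta/E$. A regular ultrapower of an infinite set has the maximal size \cite[\S4.3]{CK90}, so the size here is $|\mu^\kappa/U_\kappa|^\theta=\theta^+$.
\end{proof}

\subsection{Generic ultrafilters}

\begin{definition}
A poset \emph{measures $\theta$ with completeness $\kappa$} iff it forces that there is an ultrafilter on the ground model's power set of $\theta$ that contains no bounded sets, and such that every ground model function from $\theta$ to an ordinal below $\kappa$ is constant on a member of it.
\end{definition}

\begin{lemma}\label{gluing}
Let $\rho$ be regular, and let $\langle\kappa_i\mid i<\rho\rangle$ and $\langle\theta_i\mid i<\rho\rangle$ be nondecreasing sequences of regular cardinals above $\rho$. Suppose that each $\mathbb B_i$ measures $\theta_i$ with completeness $\kappa_i$, and that $\mathcal F\s\prod_{i<\rho}\mathbb B_i$ satisfies:
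\begin{enumerate}[label=\textup{(F\arabic*)}]
\item for all $p,q\in\mathcal F$ there is $r\in\mathcal F$ with $r(i)\le p(i),q(i)$ for all large $i<\rho$;
\item whenever each $\dot\xi_i$ is a $\mathbb B_i$-name for an ordinal, there is $p\in\mathcal F$ such that $p(i)$ decides $\dot\xi_i$ for all $i<\rho$.
\end{enumerate}
Let $I:=\bigcup_{i<\rho}\{i\}\times\theta_i$, and let $\pi:I\to\rho$ be the first coordinate map. Then every uniform ultrafilter $D$ over $\rho$ is the $\pi$-image of a uniform ultrafilter $U$ over $I$ such that every function from $I$ to an ordinal below $\sup_i\kappa_i$ factors through $\pi$ modulo $U$.
\end{lemma}
\begin{proof}
Fix names $\dot U_i$ for the generic ultrafilters. For $A\s I$ with sections $A_i\s\theta_i$, put $A$ in $U$ iff
$$\{i<\rho\mid p(i)\Vdash\check A_i\in\dot U_i\}\in D\quad\text{for some }p\in\mathcal F.$$
By (F1), $U$ is a proper filter, and by (F2) it is an ultrafilter. It contains $\pi^{-1}[Z]$ for every $Z\in D$. If $A\in U$, then $|A_i|=\theta_i$ for cofinally many $i$, so that $|A|=|I|$.

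Let $f:I\to\mu$ with $\mu<\sup_i\kappa_i$. For all large $i$, let $\dot\xi_i$ name the value that $f(i,\cdot)$ takes on a set in $\dot U_i$. Pick $p$ as in (F2), and let $g(i)$ be the value decided by $p(i)$. Then $p$ witnesses that $f=g\circ\pi$ modulo $U$.
\end{proof}

The next lemma is a form of the transfer theorems of Laver \cite{Lav82} and of Woodin and Foreman \cite{For98}; see also \cite[\S7]{EH24}.

\begin{lemma}\label{regularstep}
Suppose that $\mu=\mu^{<\mu}$, $\kappa=\mu^+$, $\diamondsuit(E^\kappa_\mu)$ holds, and $\col(\mu,\kappa)$ measures $\kappa$ with completeness $\kappa$. Then $\transfer(\kappa)$ holds.
\end{lemma}
\begin{proof}
Write $B_\xi:={}^{<\mu}\xi$. Using $\diamondsuit(E^\kappa_\mu)$, fix sets $A_\xi\s\mu\times B_\xi$ for $\xi\in E^\kappa_\mu$ such that every $A\s\mu\times B_\kappa$ satisfies $A\cap(\mu\times B_\xi)=A_\xi$ for stationarily many $\xi$. We define $p_\xi:\mu\to B_\kappa$ for $\xi<\kappa$, so that if $\eta<\xi$ then $p_\eta(i)\s p_\xi(i)$ for all large $i$.

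Let $p_0$ be constantly $\emptyset$, and let $p_{\xi+1}:=p_\xi$. At a limit $\xi$, fix an increasing cofinal sequence $\langle\eta_k\mid k<\cf(\xi)\rangle$. Choose a strictly increasing $b:\cf(\xi)\to\mu$ such that $p_{\eta_l}(i)\s p_{\eta_k}(i)$ whenever $l<k$ and $i\ge b(k)$. Put
$$q_\xi(i):=\bigcup\{p_{\eta_k}(i)\mid b(k)\le i\}.$$
If $\cf(\xi)=\mu$ and $q_\xi(i)$ has an extension $t$ with $(i,t)\in A_\xi$, let $p_\xi(i)$ be such a $t$. Otherwise, let $p_\xi(i):=q_\xi(i)$.

The family $\mathcal F:=\{p_\xi\mid\xi<\kappa\}$ satisfies (F1). For (F2), let $A$ be the set of pairs $(i,t)$ such that $t$ decides $\dot\xi_i$. Find $\xi\in E^\kappa_\mu$ at which $A$ is guessed, such that every section of $A_\xi$ is dense in $B_\xi$, and such that $p_\eta$ maps into $B_\xi$ for all $\eta<\xi$. Then $q_\xi$ maps into $B_\xi$, so $(i,p_\xi(i))\in A$ for all $i$. Now apply Lemma~\ref{gluing} with $\rho=\mu$ and $\kappa_i=\theta_i=\kappa$.
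\end{proof}

\subsection{Chromatic numbers}
The vertices of the \emph{Erd\H os--Hajnal graph} $\EH(\kappa,\mu)$ are the functions from $\kappa$ to $\mu$, and two of them are adjacent iff they agree at fewer than $\kappa$ many places. In the product $\mathcal G\times\mathcal H$, two pairs are adjacent iff they are adjacent in both coordinates. The following two lemmas are known.

\begin{lemma}[cf.\ \cite{EH68}]\label{graphs}
Let $U$ be a uniform ultrafilter over $\kappa$, and let $\mathcal G$ be a graph of size $\kappa$ whose smaller subgraphs have chromatic number at most $\mu$. Then $\chr(\mathcal G)\le\chr(\EH(\kappa,\mu))\le|\mu^\kappa/U|$.
\end{lemma}
\begin{proof}
Identify the vertices of $\mathcal G$ with $\kappa$. For each $\alpha<\kappa$, choose $c_\alpha:\kappa\to\mu$ that is a proper coloring on $\alpha$. Then $\beta\mapsto\langle c_\alpha(\beta)\mid\alpha<\kappa\rangle$ is a homomorphism into $\EH(\kappa,\mu)$, and $f\mapsto[f]_U$ is a proper coloring of the latter.
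\end{proof}

\begin{lemma}[Hajnal, \cite{Haj04}]\label{hajnal}
If $\chr(\mathcal G\times\mathcal H)\le\mu<\chr(\mathcal H)$ with $\mu$ infinite, then every subgraph of $\mathcal G$ of size less than $\chr(\mathcal H)$ has chromatic number at most $\mu$.
\end{lemma}
\begin{proof}
Let $c$ be a proper $\mu$-coloring of the product, and suppose that $\mathcal G'$ is a counterexample. Assign to each vertex $h$ of $\mathcal H$ an edge of $\mathcal G'$ on which $c(\cdot,h)$ is constant, together with the constant value. This properly colors $\mathcal H$ with fewer than $\chr(\mathcal H)$ colors.
\end{proof}

Consequently, Clause~(1) of the Main Theorem implies Clauses (4)--(6).

\subsection{Limitations}

\begin{fact}[Kunen--Prikry, \cite{KP71}]\label{kp}
If an ultrafilter is $\nu^+$-decomposable, then either it is $\cf(\nu)$-decomposable, or $\nu$ is singular and it is $\mu$-decomposable for all large regular $\mu<\nu$.
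\end{fact}

\begin{proposition}\label{optimal1}
Suppose that there are no weakly inaccessible cardinals $\le\kappa$, and that $U$ is a uniform ultrafilter over $\kappa$. If the set $S$ of regular $\mu$ with $|\mu^\kappa/U|>\mu$ is finite, then it contains every regular member of $\tr(\kappa)$.
\end{proposition}
\begin{proof}
If $U$ is $\mu$-decomposable for a regular $\mu$, then $U$ projects to a uniform ultrafilter over $\mu$, so $\mu\in S$. Hence the second alternative of Fact~\ref{kp} never occurs. As $U$ is $\cf(\kappa)$-decomposable, that fact shows that $U$ is decomposable at each regular member of the trace.
\end{proof}

A \emph{least function} for a uniform ultrafilter $U$ over a regular $\kappa$ is an $f:\kappa\to\kappa$ that is not bounded by a constant modulo $U$, while every $g<_Uf$ is.

\begin{fact}[Kanamori, \cite{Kan76}]\label{kan}
A uniform ultrafilter over a regular uncountable $\kappa$ that has no least function is $(\omega,\theta)$-regular for every infinite $\theta<\kappa$. In particular, its ultrapower of $\omega$ has size at least $2^{<\kappa}$.
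\end{fact}

\begin{proposition}\label{optimal2}
If $U$ is a uniform ultrafilter over the least inaccessible $\kappa$, then $|\mu^\kappa/U|\ge\kappa$ for some regular $\mu<\kappa$.
\end{proposition}
\begin{proof}
By Fact~\ref{kan}, we may assume that there is a least function. Passing to the image of $U$ under it, we may assume that all regressive functions are bounded modulo $U$. Then $U$ contains all clubs, so it concentrates on singular ordinals, and hence on ordinals $\delta$ of cofinality at most some fixed regular $\mu<\kappa$.

For such $\delta$, fix a cofinal map $c_\delta:\mu\to\delta$, and for $\alpha<\delta$ let $h_\alpha(\delta)$ be the least $i$ with $c_\delta(i)>\alpha$. If $|\mu^\kappa/U|<\kappa$, then some $h$ is equal modulo $U$ to $h_\alpha$ for cofinally many $\alpha<\kappa$. But then $\delta\mapsto c_\delta(h(\delta))$ is regressive and unbounded modulo $U$.
\end{proof}

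\section{Schemes and a universal collapse}\label{schemes}

Throughout this section, $\mu$ is a regular cardinal, possibly $\omega$. An \emph{atom} is a triple $(\alpha,i,x)$ where $\alpha$ is an ordinal, called its \emph{level}, and $i<3$. Atoms $(\alpha,0,x)$ are called \emph{markers} and are written $[\alpha,x]$. The other atoms serve only to carry information. For a set $Z$ of atoms, $Z\res\alpha$ is the set of its members of level less than $\alpha$.

\begin{definition}
The following two notions are defined by a simultaneous recursion on levels.

A \emph{$\mu$-condition} is a set $s$ of fewer than $\mu$ many atoms, with at most one marker at each level, such that for every $[\beta,R]\in s$, $R$ is a $\mu$-scheme of height $\beta$ and $s\res\beta\in R$.

A \emph{$\mu$-scheme of height $\alpha$} is a nonempty set $Q$ of $\mu$-conditions, all of whose atoms have level less than $\alpha$, such that:
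\begin{enumerate}[label=\textup{(S\arabic*)}]
\item $Q$ is closed under unions of nonempty $\s$-directed families of size less than $\mu$;
\item if $[\beta,R]\in s\in Q$ and $s\res\beta\s t\in R$, then $s\cup t\in Q$.
\end{enumerate}
We regard a scheme as a forcing notion under reverse inclusion.
\end{definition}

A marker $[\beta,R]$ is a promise that the part of the generic object below level $\beta$ will be generic for $R$.

\begin{lemma}\label{allconditions}
The class of all $\mu$-conditions satisfies \textup{(S1)} and \textup{(S2)}.
\end{lemma}
\begin{proof}
Let $s$ be the union of a directed family of fewer than $\mu$ many $\mu$-conditions. It has at most one marker at each level. If $[\beta,R]\in s$, then $s\res\beta$ is the directed union of the sets $t\res\beta\in R$, for $t$ a member of the family that contains $[\beta,R]$. So $s\res\beta\in R$.

Next, suppose that $s$ is a $\mu$-condition, $[\beta,R]\in s$ and $s\res\beta\s t\in R$. Then $(s\cup t)\res\beta=t$, which takes care of the markers of level at most $\beta$. If $[\gamma,R']\in s$ with $\gamma>\beta$, then $(s\cup t)\res\gamma=(s\res\gamma)\cup t$ is in $R'$ by (S2) for $R'$.
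\end{proof}

A set $Z$ of atoms is \emph{$Q$-generic} over $V$ iff $\{s\in Q\mid s\s Z\}$ is a $V$-generic filter whose union is $Z$. We then write $\dot x[Z]$ for the value of a $Q$-name $\dot x$.

\begin{lemma}\label{basic}
Let $Q$ be a $\mu$-scheme.
\begin{enumerate}
\item If $G\s Q$ is a generic filter, then every subset of $\bigcup G$ of size less than $\mu$ is included in a member of $G$. In particular, $\bigcup G$ is $Q$-generic.
\item If $[\beta,R]\in d\in Q$, then $s\mapsto s\res\beta$ is a projection from the cone of $Q$ below $d$ to the cone of $R$ below $d\res\beta$. In particular, if $Z\supseteq d$ is $Q$-generic, then $Z\res\beta$ is $R$-generic.
\item In the same situation, if $Z_0\supseteq d\res\beta$ is $R$-generic, then the quotient $\{s\in Q\mid d\s s,\ s\res\beta\s Z_0\}$ is $\mu$-closed in $V[Z_0]$. It adds a $Q$-generic $Z\supseteq d$ with $Z\res\beta=Z_0$.
\end{enumerate}
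\end{lemma}
\begin{proof}
By (S1), $Q$ is $\mu$-closed, so any fewer than $\mu$ many members of $G$ have a lower bound in $G$. This gives (1). Clause~(2) follows from (S2). For (3), a decreasing sequence in the quotient of length less than $\mu$ belongs to $V$, and its union is in the quotient.
\end{proof}

We shall construct schemes by means of the following criterion.

\begin{lemma}\label{criterion}
Let $Q$ be a $\mu$-scheme, $\PP$ a poset, and $\dot Z$ a $\PP$-name for a set of atoms from $V$. Suppose that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item it is forced that for every $w\s\dot Z$ of size less than $\mu$ there is $s\in Q$ with $w\s s\s\dot Z$;
\item for every $s\in Q$, some condition forces $s\s\dot Z$;
\item for every $p\in\PP$, there is a set $w_p$ of fewer than $\mu$ many atoms such that it is forced that $w_p\s\dot Z$ iff $p\in\dot G$.
\end{enumerate}
Then it is forced that $\dot Z$ is $Q$-generic over $V$ and that $V[\dot Z]=V[\dot G]$.
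\end{lemma}
\begin{proof}
By (i), $\{s\in Q\mid s\s\dot Z\}$ is a filter with union $\dot Z$, and by (iii) it determines $\dot G$. Let $D\s Q$ be dense and $p\in\PP$. By (i), some member of $Q$ includes $w_p$, and hence so does some $s\in D$. A condition forcing $s\s\dot Z$ forces $p\in\dot G$, so it is compatible with $p$.
\end{proof}

\begin{definition}
For an inaccessible $\kappa>\mu$, let $\LL(\mu,\kappa)$ be the set of all $\mu$-conditions in $V_\kappa$.
\end{definition}

By Lemma~\ref{allconditions}, $\LL(\mu,\kappa)$ is itself a $\mu$-scheme of height $\kappa$, and $\LL(\mu,\kappa)\cap V_\alpha$ is a $\mu$-scheme of height $\alpha$ for every $\alpha\in E^\kappa_\mu$. In particular, $[\kappa,\LL(\mu,\kappa)]$ may occur as a marker in conditions of $\LL(\mu,\tau)$ for $\tau>\kappa$.

Given a $\mu$-scheme $R$ of height $\alpha$, a set $t$ of atoms and a function $c$, write
$$t*c:=t\cup\{[\alpha,R]\}\cup\{(\alpha,1,x)\mid x\in c\}.$$
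Then $R*\theta:=\{t*c\mid t\in R,\ c\in\col(\mu,\theta)\}$ is a $\mu$-scheme of height $\alpha+1$, and it is isomorphic to $R\times\col(\mu,\theta)$.

\begin{definition}
Let $\kappa>\mu$ be inaccessible in $V$. A \emph{$\mu$-tower of length $\kappa$ over $V$} is a set $X\s V_\kappa$ of atoms, in some generic extension, such that:
\begin{itemize}
\item the levels of its markers, called its \emph{marker levels}, are cofinal in $\kappa$;
\item for every $[\alpha,Q]\in X$, $Q$ is a $\mu$-scheme of height $\alpha$ and $X\res\alpha$ is $Q$-generic over $V$.
\end{itemize}
\end{definition}

By Lemma~\ref{basic}(1), the members of $\LL(\mu,\kappa)$ that are included in such an $X$ form a filter.

\begin{lemma}\label{collapse}
Let $\kappa>\mu$ be an inaccessible limit of inaccessibles, and let $X$ be $\LL(\mu,\kappa)$-generic over $V$.
\begin{enumerate}
\item $X$ is a $\mu$-tower of length $\kappa$ over $V$.
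\item Every sequence of ordinals in $V[X]$ of length less than $\kappa$ lies in $V[X\res\alpha]$ for some marker level $\alpha$.
\item For every $\zeta<\kappa$, there is $[\beta,Q]\in X$ with $\beta>\zeta$ such that $|Q|$ is an inaccessible $\theta>\zeta$ and $Q$ forces $|\theta|=\mu$.
\end{enumerate}
In particular, $\kappa=\mu^+=2^\mu$ in $V[X]$.
\end{lemma}
\begin{proof}
Let $s\in\LL(\mu,\kappa)$, let $\zeta,\gamma<\kappa$, and let $\dot f$ name a $\gamma$-sequence of ordinals. Choose $\alpha\in E^\kappa_\mu$ above $\zeta$ such that $s\in V_\alpha$ and, for each $\xi<\gamma$, every condition in $R:=\LL(\mu,\kappa)\cap V_\alpha$ has an extension in $R$ that decides $\dot f(\xi)$. Choose an inaccessible $\theta$ with $\alpha<\theta<\kappa$. Then
$$s\cup\{[\alpha,R],[\alpha+1,R*\theta]\}$$
is a condition. It forces that $X\res\alpha$ is $R$-generic, and hence that $\dot f\in V[X\res\alpha]$. It also provides a marker as in (3). The lemma follows by density and Lemma~\ref{basic}(2).
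\end{proof}

\section{Recovering a generic from a tower}\label{recover}

In this section, $\mu$ is regular, $\tau>\mu$ is an inaccessible limit of inaccessibles, and $\lhd$ is a well-ordering of $V_\tau$ in $V$. The symbol $V_\tau$ always refers to the ground model. We first turn a generic for a collapse $\LL(\nu,\tau)$, computed in a small extension, into a $\mu$-tower over $V$. We then modify the tower so that it meets $\tau$ many prescribed dense sets.

\begin{definition}
A $\mu$-tower $Y$ of length $\tau$ is \emph{rich above $\zeta$} iff for every marker level $\alpha\ge\zeta$ there are cofinally many inaccessibles $\theta<\tau$ such that, for some marker level $\beta>\alpha$, $V[Y\res\beta]$ is a $\col(\mu,\theta)$-extension of $V[Y\res\alpha]$.
\end{definition}

\begin{lemma}\label{ground}
Suppose that:
\begin{itemize}
\item $B\in V_\tau$ is a $\mu$-scheme of height $\zeta$, and $Z$ is $B$-generic over $V$;
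\item $N$ is a model of $\zfc$ with $V\s N\s V[Z]$;
\item $\nu\in(\mu,\tau)$ is regular in $N$ and has size $\mu$ in $V[Z]$;
\item $Y$ is $\LL(\nu,\tau)^N$-generic over $V[Z]$.
\end{itemize}
Then in $V[Z][Y]$ there is a $\mu$-tower $Y'$ of length $\tau$ over $V$, rich above $\zeta$, such that $[\zeta,B]\in Y'$, $Y'\res\zeta=Z$, and $V[Y'\res(\alpha+1)]=V[Z][Y\res\alpha]$ for every marker level $\alpha>\zeta$ of $Y$.
\end{lemma}
\begin{proof}
The model $N$ is generated over $V$ by a set. So we may fix a $B$-name $\dot N$ for it that is forced to be an intermediate model of $\zfc$ in which $\nu$ is regular. Since $B$ is $\mu$-closed, the $\nu$-schemes of $\dot N$ remain closed under directed unions of size less than $\mu$ in the extension by $B$. Thus all models in this proof have the same sequences of ordinals of length less than $\mu$.

In an extension by $B$, call a name $\dot R\in V_\tau$ an \emph{$\alpha$-code} iff it is the $\lhd$-least name for its value, and this value is a $\nu$-scheme of height $\alpha$ in $\dot N$.

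By recursion on $\alpha\in(\zeta,\tau)$, we define in $V$ a set $Q(\alpha,\dot R)$ for every $B$-name $\dot R\in V_\tau$. A member of it is specified by the following data:
\begin{itemize}
\item a condition $b\in B$;
\item a set $a\s(\zeta,\alpha]$ of size less than $\mu$ with $\alpha\in a$;
\item for each $\beta\in a$, a name $\dot R_\beta$, where $\dot R_\alpha=\dot R$, and a set $F_\beta\s\dom(\dot R_\beta)$ of fewer than $\mu$ many names.
\end{itemize}
Let $\dot u_\beta$ name the union of the values of all names in $\bigcup\{F_\gamma\mid\gamma\in a,\ \gamma\le\beta\}$. We require that $b$ force the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item for $\beta\in a$, $\dot R_\beta$ is a $\beta$-code, and $\dot u_\beta$ and all members of $F_\beta$ belong to $\dot R_\beta$;
\item for $\gamma<\beta$ in $a$, $[\gamma,\dot R_\gamma]\in\dot u_\beta$ and $\dot u_\beta\res\gamma=\dot u_\gamma$.
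\end{enumerate}
The member specified by these data is
\begin{align*}
s:=b\cup\{[\zeta,B]\}&\cup\{(\beta,1,\dot r)\mid\beta\in a,\ \dot r\in F_\beta\}\cup\{(\beta,2,\dot R_\beta)\mid\beta\in a\}\\
&\cup\{[\beta+1,Q(\beta,\dot R_\beta)]\mid\beta\in a\cap\alpha\}.
\end{align*}
Note that the data can be read off from $s$.

\begin{claim}
If $Q(\alpha,\dot R)$ is nonempty, then it is a $\mu$-scheme of height $\alpha+1$, and it belongs to $V_\tau$.
\end{claim}
\begin{proof}
We argue by induction on $\alpha$. For $s$ as above, $s\res\zeta=b$, and $s\res(\beta+1)\in Q(\beta,\dot R_\beta)$ for all $\beta\in a\cap\alpha$. So $s$ is a $\mu$-condition. Requirements (a) and (b) pass to directed unions of size less than $\mu$, which gives (S1).

For (S2), an extension below a marker of level at most $\zeta$ just strengthens $b$ within $B$. Suppose then that $\beta\in a\cap\alpha$ and $s\res(\beta+1)\s t\in Q(\beta,\dot R_\beta)$. Let $\dot v$ be the name $\dot u_\beta$ as computed from $t$. Up to level $\beta$ the data of $s\cup t$ are those of $t$, and for $\gamma\in a$ above $\beta$ the name $\dot u_\gamma$ is replaced by $\dot u_\gamma\cup\dot v$. The condition $t\res\zeta$ forces that $[\beta,\dot R_\beta]\in\dot u_\gamma$ and $\dot u_\gamma\res\beta\s\dot v\in\dot R_\beta$. So it forces that $\dot u_\gamma\cup\dot v\in\dot R_\gamma$ and $(\dot u_\gamma\cup\dot v)\res\beta=\dot v$. Requirements (a) and (b) for $s\cup t$ follow.

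Finally, each $\dot R_\beta$ that occurs with $\beta<\alpha$ is forced, by some member of $B$, to be the $\lhd$-least name for the value of some name in the transitive closure of $\dot R$. Hence fewer than $\tau$ many names occur, and $Q(\alpha,\dot R)\in V_\tau$.
\end{proof}

Let $Y'$ consist of $Z\cup\{[\zeta,B]\}$ together with the following atoms, for each $[\beta,R_\beta]\in Y$ with $\beta>\zeta$, where $\dot R_\beta$ is the code of $R_\beta$:
\begin{itemize}
\item $(\beta,2,\dot R_\beta)$ and $[\beta+1,Q(\beta,\dot R_\beta)]$;
\item $(\beta,1,\dot r)$, for every $\dot r\in\dom(\dot R_\beta)$ such that $\dot r[Z]\in R_\beta$ and $\dot r[Z]\s Y$.
\end{itemize}

\begin{claim}
If $[\alpha,R]\in Y$, $\alpha>\zeta$, and $\dot R$ is the code of $R$, then $Y'\res(\alpha+1)$ is $Q(\alpha,\dot R)$-generic over $V$ and generates $V[Z][Y\res\alpha]$.
\end{claim}
\begin{proof}
Let $\PP$ consist of the conditions $(b,\dot r)$ of the two-step iteration of $B$ and $\dot R$ such that $\dot r\in\dom(\dot R)$ and $b$ forces that $\dot R$ is an $\alpha$-code. The sets $Z$ and $Y\res\alpha$ give a generic for $\PP$, and the definition of $Y'\res(\alpha+1)$ applies to any such generic. We verify the hypotheses of Lemma~\ref{criterion} for the resulting name.

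For (iii), take $w_{(b,\dot r)}:=b\cup\{(\alpha,1,\dot r)\}$. For (ii), given $s$ with data as above, take any condition of $\PP$ that extends $(b,\dot u_\alpha)$.

For (i), let $w\s Y'\res(\alpha+1)$ have size less than $\mu$. Let $a$ consist of $\alpha$ and all $\beta$ whose marker $[\beta,R_\beta]$ contributed an atom to $w$. By Lemma~\ref{basic}(1), applied in $N$, there is $r\in R$ with $r\s Y$ that contains $[\beta,R_\beta]$ for all $\beta\in a\cap\alpha$, and includes $\dot r[Z]$ for all $(\beta,1,\dot r)\in w$ with $\beta>\zeta$. For $\beta\in a$, let $F_\beta$ consist of those $\dot r$ with $(\beta,1,\dot r)\in w$, together with a name from $\dom(\dot R_\beta)$ for $r\res\beta$. Then $\dot u_\beta[Z]=r\res\beta$ for all $\beta\in a$, so (a) and (b) are true. Choose $b\in B$ with $w\res\zeta\s b\s Z$ that forces them. The resulting $s$ satisfies $w\s s\s Y'$.
\end{proof}

Thus $Y'$ is a $\mu$-tower, and it remains to check richness. Its models at marker levels $\ge\zeta$ are $V[Z]$ and the models $V[Z][Y\res\alpha]$. Given one of them, take $[\beta,Q]\in Y$ from Lemma~\ref{collapse}(3), applied in $N$, with $\beta$ and $\theta=|Q|$ sufficiently large. Then $V[Z][Y\res\beta]$ is an extension of the given model by $Q$, or by a quotient of $Q$ as in Lemma~\ref{basic}(3). This poset is $\mu$-closed, has size at most $\theta$, and collapses $\theta$ to $|\nu|=\mu$. By Fact~\ref{mcaloon}, it is equivalent to $\col(\mu,\theta)$.
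\end{proof}

The next lemma handles limit stages. It says that a chain of generic sets can be continued, provided that its models agree cofinally often with initial models of a single generic set.

\begin{lemma}\label{limit}
Let $S\in V_\tau$ be a $\mu$-scheme, and let $Y$ be $S$-generic over $V$. Suppose that in $V[Y]$ we are given a set $X\s V_\tau$ of atoms, a nonzero limit ordinal $\xi<\tau$, and markers $[\alpha_\eta,Q_\eta]\in X$ and $[\beta_\eta,R_\eta]\in Y$ for $\eta<\xi$, such that:
\begin{itemize}
\item $\langle\alpha_\eta\mid\eta<\xi\rangle$ and $\langle\beta_\eta\mid\eta<\xi\rangle$ are strictly increasing;
\item all atoms of $X$ have level less than $\gamma:=\sup_{\eta<\xi}\alpha_\eta$;
\item $Q_\eta$ is a $\mu$-scheme of height $\alpha_\eta$, and $X\res\alpha_\eta$ is $Q_\eta$-generic over $V$;
\item $V[X\res\alpha_\eta]=V[Y\res\beta_\eta]$.
\end{itemize}
Then there are a $\mu$-scheme $Q^*\in V_\tau$ of height $\gamma+1$ and a $Q^*$-generic $X^*$ with $X^*\res\gamma=X$ and $V[X^*]=V[Y]$.
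\end{lemma}
\begin{proof}
A \emph{link} is a tuple $\ell=(\alpha_\ell,Q_\ell,\beta_\ell,R_\ell,\dot x_\ell,\dot y_\ell)\in V_\tau$, where $Q_\ell$ and $R_\ell$ are $\mu$-schemes of heights $\alpha_\ell<\gamma$ and $\beta_\ell$, $\dot x_\ell$ is an $R_\ell$-name, and $\dot y_\ell$ is a $Q_\ell$-name. It \emph{holds} for $(X,Y)$ iff $[\alpha_\ell,Q_\ell]\in X$, $[\beta_\ell,R_\ell]\in Y$, $X\res\alpha_\ell$ is $Q_\ell$-generic over $V$, and
$$\dot x_\ell[Y\res\beta_\ell]=X\res\alpha_\ell,\qquad\dot y_\ell[X\res\alpha_\ell]=Y\res\beta_\ell.$$
In $V[Y]$, choose one link that holds for each $\eta<\xi$, and let $\Lambda$ be the set of these links. Since $\tau$ is regular in $V[Y]$, there is $\theta<\tau$ with $\Lambda\s V_\theta$. Fix $S$-names $\dot X$ and $\dot\Lambda$, and a condition $y_0\s Y$ in $S$ that forces the following:
\begin{itemize}
\item $\dot\Lambda\s V_\theta$ is a nonempty set of links that hold for $(\dot X,\dot Y)$;
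\item the maps $\ell\mapsto\alpha_\ell$ and $\ell\mapsto\beta_\ell$ are injective on $\dot\Lambda$ and order it in the same way;
\item every atom of $\dot X$ has level less than $\alpha_\ell$ for some $\ell\in\dot\Lambda$.
\end{itemize}

Write
$$\langle x,y,F\rangle:=x\cup\{(\gamma,1,a)\mid a\in y\}\cup\{(\gamma,2,\ell)\mid\ell\in F\},$$
and let $X^*:=\langle X,Y,\Lambda\rangle$. Let $Q^*$ be the set of all $\langle x,y,F\rangle$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $x$ is a $\mu$-condition, $y_0\s y\in S$, and $F$ is a set of fewer than $\mu$ many links with $y\Vdash F\s\dot\Lambda$;
\item for every $\ell\in F$, $[\alpha_\ell,Q_\ell]\in x$ and $[\beta_\ell,R_\ell]\in y$;
\item every other atom of $x$ has level less than $\alpha_\ell$ for some $\ell\in F$;
\item for every $\ell\in F$, $x\res\alpha_\ell$ forces in $Q_\ell$ that $\dot y_\ell$ is $R_\ell$-generic over $V$, that $y\res\beta_\ell\s\dot y_\ell$, and that $\dot x_\ell[\dot y_\ell]$ is the $Q_\ell$-generic set.
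\end{enumerate}
These requirements pass to directed unions of size less than $\mu$. By Lemma~\ref{allconditions} and (c), they also persist when $x$ is extended below one of its markers. So $Q^*\in V_\tau$ satisfies (S1) and (S2). We apply Lemma~\ref{criterion} to the cone of $S$ below $y_0$ and the name $\dot X^*:=\langle\dot X,\dot Y,\dot\Lambda\rangle$. Hypothesis~(iii) holds with $w_y:=\langle\emptyset,y,\emptyset\rangle$. The next two claims give (i) and (ii), and the first also shows that $Q^*\neq\emptyset$.

\begin{claim}
In any extension by $S$ below $y_0$, every $w\s X^*$ of size less than $\mu$ is included in some $s\in Q^*$ with $s\s X^*$.
\end{claim}
\begin{proof}
Choose a nonempty $F\s\Lambda$ of size less than $\mu$ that contains the links occurring in $w$, and such that each atom of $w\res\gamma$ has level less than some $\alpha_\ell$ with $\ell\in F$. Choose $y\s Y$ in $S$ that satisfies (a) and (b) and contains every $a$ with $(\gamma,1,a)\in w$. Each $\ell\in F$ holds, so some $t_\ell\s X$ in $Q_\ell$ forces the statement in (d). Let
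$$w_0:=(w\res\gamma)\cup\bigcup_{\ell\in F}\bigl(t_\ell\cup\{[\alpha_\ell,Q_\ell]\}\bigr).$$

$\br$ If $F$ has a last element $\ell$, pick $t\in Q_\ell$ with $w_0\res\alpha_\ell\s t\s X$, and let $x:=t\cup\{[\alpha_\ell,Q_\ell]\}$.

$\br$ Otherwise $F$ is infinite, so $\mu>\omega$. Given $w_n$, pick $t^n_\ell\in Q_\ell$ with $w_n\res\alpha_\ell\s t^n_\ell\s X$ for each $\ell\in F$, and let $w_{n+1}:=\bigcup_{\ell\in F}t^n_\ell$. Let $x:=\bigcup_nw_n$, so that $x\res\alpha_\ell=\bigcup_nt^n_\ell\in Q_\ell$ for every $\ell\in F$.

In both cases $x$ is a $\mu$-condition, and $s:=\langle x,y,F\rangle$ is as required.
\end{proof}

\begin{claim}
For every $\langle x,y,F\rangle\in Q^*$, some extension of $y$ forces $\langle x,y,F\rangle\s\dot X^*$.
\end{claim}
\begin{proof}
Enumerate $F$ in increasing order as $\langle\ell_i\mid i<\sigma\rangle$, where $\sigma<\mu$, and abbreviate the subscript $\ell_i$ to $i$. We build an increasing continuous sequence of $\mu$-conditions $\langle x^i\mid i\le\sigma\rangle$ with $x^0=x$, and conditions $z_i\in R_i$, such that:
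\begin{itemize}
\item $z_i$ includes $y\res\beta_i$ and all $z_k$ for $k<i$;
\item $z_i$ forces in $R_i$ that $x\res\alpha_i\s\dot x_i$;
\item $x^{i+1}\res\alpha_i$ forces in $Q_i$ that $z_i\s\dot y_i$.
\end{itemize}

Suppose that $x^i$ has been defined. Force over $V$ to obtain a $Q_i$-generic $X'\supseteq x^i\res\alpha_i$. By (d), $Y':=\dot y_i[X']$ is $R_i$-generic, includes $y\res\beta_i$, and satisfies $\dot x_i[Y']=X'$. By Lemma~\ref{basic}(3), a further forcing gives an $S$-generic $Y''\supseteq y$ with $Y''\res\beta_i=Y'$. Let $X'':=\dot X[Y'']$. By (a), all links of $F$ hold for $(X'',Y'')$. From $\ell_i$ we get $X''\res\alpha_i=\dot x_i[Y']=X'$. From $\ell_k$, for $k<i$, we then get
$$z_k\s\dot y_k[X'\res\alpha_k]=Y''\res\beta_k\s Y'.$$
So there is $z_i\s Y'$ in $R_i$ that satisfies the first two requirements. Pick $t\in Q_i$ with $x^i\res\alpha_i\s t\s X'$ that forces $z_i\s\dot y_i$, and let $x^{i+1}:=x^i\cup t$. The objects $z_i$ and $x^{i+1}$ are in $V$, and the requirements are statements about $V$. So the recursion can be carried out in $V$.

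By (S2), each $y\cup z_i$ is in $S$, so by (S1), $y^*:=y\cup\bigcup_{i<\sigma}z_i$ is in $S$. For each $i$, the condition $y^*$ forces that $\ell_i$ holds, and hence that $[\alpha_i,Q_i]\in\dot X$ and $x\res\alpha_i\s\dot x_i[\dot Y\res\beta_i]\s\dot X$. By (c), it forces $x\s\dot X$.
\end{proof}
The lemma now follows from Lemma~\ref{criterion}.
\end{proof}

\begin{theorem}\label{reproduce}
Let $Y$ be a $\mu$-tower of length $\tau$ over $V$, in a generic extension in which $\tau$ is regular. Suppose that $[\zeta,B]\in Y$ and that $Y$ is rich above $\zeta$. Let $\langle D_\xi\mid\xi<\tau\rangle\in V$ be a sequence of dense subsets of $\LL(\mu,\tau)$. Then in that extension there is a $\mu$-tower $X$ of length $\tau$ over $V$ such that:
\begin{enumerate}
\item $X\res\zeta=Y\res\zeta$;
\item every $D_\xi$ has a member included in $X$;
\item for every $\beta<\tau$, $Y\res\beta\in V[X\res\alpha]$ for some marker level $\alpha$ of $X$.
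\end{enumerate}
\end{theorem}
\begin{proof}
By recursion on $\xi<\tau$, we choose strictly increasing marker levels $\beta_\xi$ of $Y$, $\mu$-schemes $Q_\xi\in V_\tau$ of heights $\alpha_\xi$, and $Q_\xi$-generic sets $X_\xi$, such that:
\begin{itemize}
\item $V[X_\xi]=V[Y\res\beta_\xi]$;
\item for $\eta<\xi$, $[\alpha_\eta,Q_\eta]\in X_\xi$ and $X_\xi\res\alpha_\eta=X_\eta$;
\item if $\xi=\eta+1$, then $X_\xi$ includes a member of $D_\eta$.
\end{itemize}
Start with $\alpha_0=\beta_0:=\zeta$, $Q_0:=B$ and $X_0:=Y\res\zeta$. At each later stage, take the least possible $\beta_\xi$, and then the $\lhd$-least triple consisting of $\alpha_\xi$, $Q_\xi$ and a name whose value at $Y\res\beta_\xi$ is a suitable $X_\xi$. The requirements are absolute, since they quantify only over dense sets and names in $V_\tau$. Consequently, the construction below $\xi$ belongs to $V[Y\res\beta]$ for every marker level $\beta\ge\sup_{\eta<\xi}\beta_\eta$. We check that a choice is always possible.

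$\br$ Suppose that $\xi=\eta+1$. The set $\{d\res\alpha_\eta\mid[\alpha_\eta,Q_\eta]\in d\in D_\eta\}$ is dense in $Q_\eta$. So there is $d\in D_\eta$ that contains $[\alpha_\eta,Q_\eta]$ and has $d\res\alpha_\eta\s X_\eta$. Pick $\gamma\in E^\tau_\mu$ with $d\in V_\gamma$, and let $R:=\LL(\mu,\tau)\cap V_\gamma$. By Lemma~\ref{basic}(3), the quotient
$$R':=\{s\in R\mid d\s s,\ s\res\alpha_\eta\s X_\eta\}$$
is $\mu$-closed in $V[X_\eta]$. By richness and Fact~\ref{mcaloon}, there are an inaccessible $\theta>\gamma$ and a marker level $\beta>\beta_\eta$ such that $V[Y\res\beta]$ is an extension of $V[X_\eta]$ by $R'\times\col(\mu,\theta)$. This gives an $R$-generic $Z\supseteq d$ with $Z\res\alpha_\eta=X_\eta$, and a generic function $h:\mu\to\theta$, with $V[Y\res\beta]=V[Z][h]$. The scheme $R*\theta$ and its generic set $Z*h$ are suitable.

$\br$ Suppose that $\xi$ is a limit. As $\tau$ is regular, there is $[\beta,S]\in Y$ with $\beta\ge\sup_{\eta<\xi}\beta_\eta$. Apply Lemma~\ref{limit} to $Y\res\beta$ and $\bigcup_{\eta<\xi}X_\eta$.

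Finally, let $X:=\bigcup_{\xi<\tau}X_\xi$. It is a tower by Lemma~\ref{basic}(2).
\end{proof}

\section{Lifting almost huge embeddings}\label{lifting}

Write $\kappa\Rightarrow\tau$ iff there is an elementary embedding $j:V\to M$ with critical point $\kappa$ such that $j(\kappa)=\tau$ and ${}^{<\tau}M\s M$. In this case, both $\kappa$ and $\tau$ are inaccessible limits of inaccessibles.

By \cite[Theorem~24.11]{Kan03}, the relation $\kappa\Rightarrow\tau$ is equivalent to the existence of a suitable coherent sequence of normal measures on $\mathcal P_\kappa(\xi)$ for $\kappa\le\xi<\tau$, so it depends only on $V_{\tau+1}$. We always take $j$ to be the direct limit of the corresponding ultrapowers. An ordinal below $j(\vartheta)$ is then represented by a function from some $\mathcal P_\kappa(\xi)$ to $\vartheta$, and hence
\begin{equation}\label{count}
|j(\vartheta)|\le\tau\quad\text{for every }\vartheta<\tau.
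\end{equation}
The relation is preserved by forcing of size less than $\kappa$. The following is standard.

\begin{lemma}\label{chain}
If $\Omega_0$ is huge, then there is a cofinal $A\s\Omega_0$ such that $\kappa\Rightarrow\tau$ for all $\kappa<\tau$ in $A$.
\end{lemma}
\begin{proof}
Let $j:V\to M$ witness hugeness, and let $E$ be the derived normal measure on $\Omega_0$. As $V_{j(\Omega_0)+1}\s M$, the model $M$ satisfies $\Omega_0\Rightarrow j(\Omega_0)$, so $A_0:=\{\kappa\mid\kappa\Rightarrow\Omega_0\}$ is in $E$. For $\kappa\in A_0$, $M$ satisfies $\kappa\Rightarrow\Omega_0$, so $\{\tau<\Omega_0\mid\kappa\Rightarrow\tau\}\in E$. Intersect $A_0$ with the diagonal intersection of these sets.
\end{proof}

Generic ultrafilters of the kind produced next were obtained in \cite{Esk16} for a single $\kappa$, and in \cite{EH24} for $\nu=\kappa$. See also \cite{MS26} for the case $\mu=\omega$, obtained from determinacy hypotheses. What we need is that an arbitrary $\kappa$-directed closed forcing may intervene between the two collapses, and that the second collapse may be computed in an intermediate model.

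\begin{theorem}\label{lift}
Suppose that:
\begin{itemize}
\item $\mu<\kappa\le\nu<\tau$, $\mu$ is regular, and $\kappa\Rightarrow\tau$;
\item $X_0$ is $\LL(\mu,\kappa)$-generic over $V$;
\item $N'=V[X_0][e]$, where $e$ is generic for a $\kappa$-directed closed poset $\mathbb E\in V[X_0]$ of size less than $\tau$;
\item $N$ is a model of $\zfc$ with $V[X_0]\s N\s N'$, in which $\nu$ is regular;
\item $Y$ is $\LL(\nu,\tau)^N$-generic over $N'$.
\end{itemize}
Let $\theta\in[\kappa,\nu]$ be regular in $V$. Then, in $N'[Y]$, $\col(\mu,\nu)$ measures $\theta$ with completeness $\kappa$.
\end{theorem}
\begin{proof}
Let $j:V\to M$ witness $\kappa\Rightarrow\tau$. Fix an inaccessible $\vartheta<\tau$ above $\nu$ and $|\mathbb E|$. In $N[Y]$ we have $|\vartheta|=\nu$, so we may force with $\col(\mu,\vartheta)$ in place of $\col(\mu,\nu)$. Let $g$ be generic for it over $N'[Y]$. Put $N'':=N'[g]$ and $V^*:=N''[Y]$. By the product lemma, $Y$ is generic over $N''$. We work in $V^*$.

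\begin{claim}\label{capture}
Let $K$ be $N'$ or $N''$. Every sequence of ordinals in $K[Y]$ of length less than $\tau$ lies in $K[Y\res\alpha]$ for some marker level $\alpha$ of $Y$. In particular, $\tau$ is regular in $V^*$.
\end{claim}
\begin{proof}
By the intermediate model theorem, $K$ is an extension of $N$ by a poset of size less than $\tau$. Then $K[Y]$ is an extension of $N[Y]$ by the same poset. The sequence has a name in $N[Y]$ that is coded by fewer than $\tau$ many ordinals, and Lemma~\ref{collapse}(2) applies to this code.
\end{proof}

\begin{claim}
The embedding $j$ extends to $j:N'\to M'$, where $M'$ is closed under sequences of length less than $\tau$ in $V^*$.
\end{claim}
\begin{proof}
By Fact~\ref{mcaloon}, $N''=V[X_0][h]$ for some $h$ that is $\col(\mu,\vartheta)$-generic over $V[X_0]$. So $N''=V[Z]$, where $Z:=X_0*h$ is generic for the scheme $B:=\LL(\mu,\kappa)*\vartheta$. Let $Y'$ be the tower given by Lemma~\ref{ground}.

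Since $V_\tau\s M$, we have $j(\LL(\mu,\kappa))=\LL(\mu,\tau)$. By \eqref{count}, its dense subsets in $M$ can be listed in $V$ in a sequence of length $\tau$. Apply Theorem~\ref{reproduce} to $Y'$ and this list. We obtain a tower $X\supseteq X_0$ that is $\LL(\mu,\tau)$-generic over $M$. As $j$ fixes every condition of $\LL(\mu,\kappa)$, it extends to $j:V[X_0]\to M[X]$.

Let $f\in V^*$ be a sequence of ordinals of length less than $\tau$. By Claim~\ref{capture} and Theorem~\ref{reproduce}(3), $f\in V[X\res\alpha]$ for some $[\alpha,Q]\in X$. It has a nice $Q$-name of size less than $\tau$, and this name belongs to $M$. So $f\in M[X]$. Thus $M[X]$ is closed under sequences of length less than $\tau$.

It follows that $j(\mathbb E)$ is $\tau$-directed closed in $V^*$, and so $j[e]$ has a lower bound. By \eqref{count}, $M[X]$ contains at most $\tau$ many subsets of $j(\mathbb E)$. So we may build an $M[X]$-generic $e^*\supseteq j[e]$, and extend $j$ to a map from $N'$ to $M':=M[X][e^*]$. This model contains all sequences of ordinals of length less than $\tau$, so it has the required closure.
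\end{proof}

To deal with $Y$, we use a chain of partial master conditions, as in \cite{Mag79}. Let $C$ be the set of marker levels of $Y$, and write $[\alpha,R_\alpha]$ for the marker at $\alpha\in C$. The models $N$ and $N'$ have the same sequences of ordinals of length less than $\kappa$, so in $N'$ the scheme $R_\alpha$ is closed under directed unions of size less than $\kappa$. Hence $j(R_\alpha)$ is closed under directed unions of size less than $\tau$ in $V^*$, and it satisfies (S2). In particular,
$$k_\alpha:=\bigcup\{j(r)\mid r\in R_\alpha,\ r\s Y\}$$
belongs to $j(R_\alpha)$. For $\beta<\alpha$ in $C$, we have $[j(\beta),j(R_\beta)]\in k_\alpha$ and $k_\alpha\res j(\beta)=k_\beta$.

Let $\delta:=\sup j[\theta]$. Since $j[\theta]\in M$ and $j(\theta)\ge\tau$ is regular in $M$, we have $\delta<j(\theta)$. By recursion on $\alpha\in C$, we choose a $\s$-increasing sequence of conditions $m_\alpha\in j(R_\alpha)$ with $k_\alpha\s m_\alpha$. At stage $\alpha$, each $k_\alpha\cup m_\beta$ with $\beta\in C\cap\alpha$ is in $j(R_\alpha)$ by (S2), and hence so is $k_\alpha\cup\bigcup_{\beta\in C\cap\alpha}m_\beta$. Extend this to a condition $m_\alpha$ that decides $j(\dot f)(\delta)$ for every nice $R_\alpha$-name $\dot f\in N'$ for a function from $\theta$ to a fixed ordinal below $\kappa$. This is possible because there are fewer than $\tau$ many such names. Let $\Phi(\alpha,\dot f)<\kappa$ be the decided value.

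\begin{claim}\label{realize}
Let $(\alpha_1,\dot f_1),\ldots,(\alpha_n,\dot f_n)$ be in the domain of $\Phi$. Then there are cofinally many $\xi<\theta$ such that $\dot f_l[Y\res\alpha_l](\xi)=\Phi(\alpha_l,\dot f_l)$ for all $l$.
\end{claim}
\begin{proof}
Otherwise, take $\beta\in C$ above all the $\alpha_l$. Find $\eta<\theta$ and $r\s Y$ in $R_\beta$ such that $r$ contains the markers $[\alpha_l,R_{\alpha_l}]$ and forces over $N'$ that no $\xi\in[\eta,\theta)$ gives these $n$ values. The values are fixed by $j$, so $j(r)$ forces that no $\xi\in[j(\eta),j(\theta))$ gives them for the names $j(\dot f_l)$. But $m_\beta\supseteq j(r)$, and $m_\beta\res j(\alpha_l)\supseteq m_{\alpha_l}$ for each $l$, so $m_\beta$ forces that $\delta$ does.
\end{proof}

By Claim~\ref{capture}, every function $f\in N'[Y]$ from $\theta$ to an ordinal below $\kappa$ has the form $\dot f[Y\res\alpha]$. By Claim~\ref{realize}, $\Phi(f):=\Phi(\alpha,\dot f)$ does not depend on the representation. Let $U$ consist of the subsets of $\theta$ in $N'[Y]$ whose characteristic function has $\Phi$-value $1$. Claim~\ref{realize}, applied to at most three functions at a time, shows that $U$ is an ultrafilter with no bounded members, and that $f^{-1}[\{\Phi(f)\}]\in U$ for every such $f$.
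\end{proof}

\section{An iteration with cuts}\label{iteration}

Fix $\Omega_0$ and $A$ as in Lemma~\ref{chain}. Define a continuous sequence $\langle\chi_\xi\mid\xi\le\Omega_0\rangle$ by $\chi_0:=\omega$ and
$$\chi_{\xi+1}:=\begin{cases}\chi_\xi^+,&\text{if }\xi\text{ is a nonzero limit ordinal};\\ \min(A\setminus(\chi_\xi+1)),&\text{otherwise.}\end{cases}$$
Let $\Omega$ be the least regular limit point of this sequence, so that $\Omega\le\Omega_0$ is inaccessible. Let $\mathcal K$ be the set of terms below $\Omega$, let $\mathcal S$ be the set of limit points in $\mathcal K$, and let $\mathcal R:=\mathcal K\setminus\mathcal S$. Members of $\mathcal S$ are singular and members of $\mathcal R$ are regular. For $\mu\in\mathcal R$, let $\mu^*\in A$ be the next member of $\mathcal K$. For $\lambda\in\mathcal S$, the symbol $\lambda^+$ denotes the successor in $V$.

A \emph{cell} is a pair $(\mu,\gamma)$ with $\mu\in\mathcal R$ such that $\gamma=\mu$ or $\mu<\gamma\in\mathcal S$. Its \emph{row} is $\mu$ and its \emph{column} is $\gamma$. A set $c\s\mathcal R$ \emph{cuts} the cell iff $\mu<\theta\le\gamma$ for some $\theta\in c$. Note that cells $(\mu,\mu)$ are never cut.

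\begin{definition}
By recursion on $\eta\in\mathcal K\cup\{\Omega\}$, we define a poset $\PP_\eta$. A condition is a function $p$ on the set of all cells with column less than $\eta$, such that $p(\mu,\gamma)$ is a $\PP_\gamma$-name for a member of
\begin{itemize}
\item $\LL(\mu,\mu^*)$, if $\gamma=\mu$;
\item $\col(\mu,\gamma^+)$, if $\gamma\in\mathcal S$.
\end{itemize}
Write $p\res\gamma$ for the restriction of $p$ to the columns below $\gamma$. We let $q\le p$ iff there is a finite $c\s\mathcal R$ such that, for every cell $(\mu,\gamma)$ not cut by $c$,
\begin{equation}\label{extend}
q\res\gamma\Vdash_{\PP_\gamma}q(\mu,\gamma)\supseteq p(\mu,\gamma).
\end{equation}
For $\theta\in\mathcal R$ with $\theta\le\eta$, we let $q\le_\theta p$ iff $q\res\theta\le p\res\theta$ and \eqref{extend} holds for every cell with row at least $\theta$.
\end{definition}

As usual, the names are drawn from sets of nice names. Thus $|\PP_\gamma|<\mu^*$ whenever $\gamma\le\mu\in\mathcal R$. Restriction to an initial set of columns is a projection, and $\PP_{\mu^*}$ is the two-step iteration of $\PP_\mu$ and $\LL(\mu,\mu^*)$. The definition presupposes that members of $\mathcal R$ stay regular, which is verified along the recursion in Lemma~\ref{closure}. Unless another ordering is indicated, $\PP_\eta$ is ordered by $\le$, and $G_\eta$ denotes a generic for it.

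\begin{lemma}\label{project}
Let $\theta\le\theta'\le\eta$, with $\theta,\theta'\in\mathcal R$.
\begin{enumerate}
\item $q\le_\theta p$ implies $q\le_{\theta'}p$, which implies $q\le p$.
\item If $q\le p$, then there is $q'\le_\theta p$ with $q'\le q\le q'$. If $q\le_{\theta'}p$, then we may in addition have $q'\le_{\theta'}q$.
\end{enumerate}
In particular, the identity is a projection from $(\PP_\eta,\le_\theta)$ to $(\PP_\eta,\le)$.
\end{lemma}
\begin{proof}
If $q\le_\theta p$ and $c\s\theta$ witnesses $q\res\theta\le p\res\theta$, then $c\cup\{\theta\}$ witnesses $q\le p$. This gives (1).

For (2), let $c$ witness $q\le p$, with $c\s\theta'+1$ in case $q\le_{\theta'}p$. Let $q'$ agree with $p$ on the cells cut by $c$, and with $q$ elsewhere. Then $c$ witnesses $q'\le q\le q'$, so \eqref{extend} holds for $q'$ and $p$ at every cell. If $c\s\theta'+1$, then $q'$ and $q$ agree on all rows from $\theta'$ on.
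\end{proof}

\begin{lemma}\label{closure}
Let $\eta\in\mathcal K\cup\{\Omega\}$.
\begin{enumerate}
\item For $\theta\in\mathcal R$ with $\theta\le\eta$, an extension by $(\PP_\eta,\le_\theta)$ is an extension of $V[G_\theta]$ by a $\theta$-directed closed poset of size at most $|\PP_\eta|$. Consequently, $V[G_\eta]$ and $V[G_\theta]$ have the same sequences of ordinals of length less than $\theta$.
\item Every member of $\mathcal R$ is regular in $V[G_\eta]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction on $\eta$.

(1) For $r\in\PP_\theta$, let $r\cat q$ be the result of replacing $q\res\theta$ by $r$. The quotient of $(\PP_\eta,\le_\theta)$ by $G_\theta$ is $\{p\mid p\res\theta\in G_\theta\}$. On this set, let $q\preceq p$ iff $r\cat q\le_\theta p$ for some $r\in G_\theta$ below $q\res\theta$. This preorder contains $\le_\theta$, and if $q\preceq p$ then every $\le_\theta$-extension of $q$ in the quotient is $\le_\theta$-compatible with $p$ there. So the two orderings give the same extensions. We show that $\preceq$ is $\theta$-directed closed.

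Suppose that $r\in G_\theta$ forces that $\{\dot p_k\mid k<\sigma\}$ is $\preceq$-directed, where $\sigma<\theta$. Define $q$ with $q\res\theta=r$ as follows. For a cell $(\mu,\gamma)$ with $\mu\ge\theta$, let $q(\mu,\gamma)$ name the union of the values of the names $\dot p_k(\mu,\gamma)$, $k<\sigma$, if these values form a directed family, and $\emptyset$ otherwise. By (2) at $\gamma$, this names a condition. In the remaining cells, put a name for $\emptyset$.

We show by induction on $\gamma\ge\theta$ that if $r'\le r,p\res\theta$ forces $\dot p_k=\check p$, then $(r'\cat q)\res\gamma\le_\theta p\res\gamma$. It suffices to deduce from this statement at $\gamma$ that $q\res\gamma$ forces the families in column $\gamma$ to be directed. The statement implies that $q\res\gamma$ forces $\dot p_k\res\gamma\in\dot G_\gamma$ for all $k$. If $r''\in G_\theta$ witnesses $p_l\preceq p_k$, then $(r''\cat p_l)\res\gamma$ is in $G_\gamma$ and forces $p_l(\mu,\gamma)\supseteq p_k(\mu,\gamma)$ for all $\mu\ge\theta$. So the families are directed, and $q$ is a $\preceq$-lower bound.

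The last assertion of (1) follows from Lemma~\ref{project}.

(2) Let $\mu\in\mathcal R$ be uncountable. If $\mu<\eta$, use (1) and the induction hypothesis. Assume now that $\eta\le\mu$.

$\br$ Suppose that $\mu=\nu^*$. If $\eta<\mu$, then $|\PP_\eta|<\mu$. If $\eta=\mu$, apply Lemma~\ref{collapse} in $V[G_\nu]$.

$\br$ Suppose that $\mu=\lambda^+$ with $\lambda\in\mathcal S$. If $\eta<\lambda$, then $|\PP_\eta|<\lambda$. Otherwise, were $\mu$ singular in $V[G_\eta]$, its cofinality would be less than $\lambda$. By (1), a short cofinal sequence would lie in $V[G_\theta]$ for some $\theta\in\mathcal R\cap\lambda$, which is impossible since $|\PP_\theta|<\lambda$.
\end{proof}

\begin{corollary}\label{cardinals}
In $V[G_\Omega]$, $\Omega$ is inaccessible, the regular cardinals below $\Omega$ are the members of $\mathcal R$, the singular ones are the members of $\mathcal S$, and $\gch$ holds below $\Omega$.
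\end{corollary}
\begin{proof}
By Lemma~\ref{closure}(1), every sequence of ordinals of length less than $\Omega$ lies in an extension by a poset of size less than $\Omega$. So $\Omega$ is inaccessible. For $\mu\in\mathcal R$, Lemma~\ref{collapse} gives $\mu^*=\mu^+=2^\mu$ in $V[G_{\mu^*}]$, and this persists. For $\lambda\in\mathcal S$ and $\nu:=\lambda^+$, all subsets of $\lambda$ lie in $V[G_\nu]$, where there are fewer than $\nu^*$ many of them. So $2^\lambda=\nu$ in $V[G_\Omega]$.
\end{proof}

\section{The final model}\label{final}

Let $W$ be the rank initial segment of $V[G_\Omega]$ of height $\Omega$. By Corollary~\ref{cardinals}, it is a model of $\zfc+\gch$ with no inaccessible cardinals. Its uncountable cardinals are the $\mu^*$ for $\mu\in\mathcal R$, and the $\lambda$ and $\lambda^+$ for $\lambda\in\mathcal S$.

For $\tau\in\mathcal R\cap A$, the models $W$ and $V[G_\tau]$ have the same bounded subsets of $\tau$. So if $\kappa<\tau$, they have the same ultrafilters over $\kappa^\downarrow$ and the same functions from $\kappa$ to $\kappa$, and it suffices to verify $\transfer(\kappa)$ in $V[G_\tau]$. Note also that for $\mu<\nu$ in $\mathcal R$, the relation $\mu^*\Rightarrow\nu^*$ holds in $V[G_\mu]$, since $|\PP_\mu|<\mu^*$. So $V[G_\mu]$ may serve as the ground model in Theorem~\ref{lift}.

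\subsection{Successors of regular cardinals}

\begin{lemma}\label{finalregular}
For every $\mu\in\mathcal R$, $\transfer(\mu^*)$ holds in $W$.
\end{lemma}
\begin{proof}
Let $\kappa:=\mu^*$ and $\tau:=\kappa^*$. Apply Theorem~\ref{lift} over $V[G_\mu]$, with $\nu=\theta=\kappa$ and $N=N'=V[G_\kappa]$. It shows that in $V[G_\tau]$, $\col(\mu,\kappa)$ measures $\kappa$ with completeness $\kappa$.

By Lemma~\ref{collapse}(3), Fact~\ref{mcaloon} and Lemma~\ref{basic}(3), $V[G_\tau]$ is obtained from $V[G_\kappa]$ by forcing with $\Add(\kappa,1)$ and then with a $\kappa$-closed poset. The former forces $\diamondsuit(E^\kappa_\mu)$ and the latter preserves it. Also $\mu^{<\mu}=\mu$, by Corollary~\ref{cardinals}. So Lemma~\ref{regularstep} applies.
\end{proof}

\subsection{Singular cardinals and their successors}

\begin{lemma}\label{finalsingular}
For every $\lambda\in\mathcal S$, both $\transfer(\lambda)$ and $\transfer(\lambda^+)$ hold in $W$.
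\end{lemma}
\begin{proof}
Let $\nu:=\lambda^+$, $\tau:=\nu^*$ and $N:=V[G_\nu]$. Then $V[G_\tau]=N[Y]$, where $Y$ is $\LL(\nu,\tau)^N$-generic over $N$. We work in $N[Y]$. For $\mu\in\mathcal R\cap\lambda$, let
$$\TT_\mu:=(G_\nu,\le_\mu).$$
By Lemma~\ref{project}, this poset of $N$ is the quotient of $(\PP_\nu,\le_\mu)$ by $G_\nu$. Moreover, for $\mu<\mu'$, the identity is a projection from $\TT_\mu$ to $\TT_{\mu'}$.

\begin{claim}\label{measures}
Let $\mu\in\mathcal R\cap\lambda$, $\kappa:=\mu^*$ and $\theta\in\{\kappa,\nu\}$. Then $\TT_\mu$ measures $\theta$ with completeness $\kappa$.
\end{claim}
\begin{proof}
Let $H$ be $\TT_\kappa$-generic over $N[Y]$, and let $N':=N[H]$. Then $Y$ is generic over $N'$. By Lemma~\ref{closure}(1), $N'$ is an extension of $V[G_\kappa]$ by a $\kappa$-directed closed poset of size less than $\tau$. By Theorem~\ref{lift}, applied over $V[G_\mu]$, $\col(\mu,\nu)$ measures $\theta$ with completeness $\kappa$ in $N'[Y]$. Restricting the generic ultrafilter to $N[Y]$, we see that $\TT_\kappa\times\col(\mu,\nu)$ does the same in $N[Y]$.

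It remains to show that $p\mapsto(p,p(\mu,\lambda)[G_\lambda])$ is a projection from $\TT_\mu$ to this product. It is order-preserving. The cells $(\mu,\gamma)$ with $\gamma\in\mathcal S$ have row below $\kappa$ and column above $\kappa$. So changing a condition of $G_\nu$ in these cells yields a $\le_\kappa$-equivalent condition of $G_\nu$. In particular, the range of the map is dense.

Now let $(t,c)$ extend the image of $p$. Obtain $t'$ from $t$ by copying $p(\mu,\gamma)$ for all $\gamma\in\mathcal S\cap(\mu,\lambda)$, and by putting in the cell $(\mu,\lambda)$ a name that is forced to extend $p(\mu,\lambda)$ and whose value is $c$. Then $t'\res\kappa=t\res\kappa\le p\res\kappa$, which gives $t'\res\mu\le p\res\mu$ and \eqref{extend} at the cell $(\mu,\mu)$. The other cells of row $\mu$ satisfy \eqref{extend} by construction, and those of higher rows satisfy it because $t\le_\kappa p$. So $t'\le_\mu p$, and the image of $t'$ extends $(t,c)$.
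\end{proof}

Let $\rho:=\cf(\lambda)$, and fix an increasing sequence $\langle\mu_i\mid i<\rho\rangle$ of members of $\mathcal R$ that is cofinal in $\lambda$, with $\mu_0>\rho$. Let $\mathcal F\s\prod_{i<\rho}\TT_{\mu_i}$ be the set of constant sequences with value in $G_\nu$.

\begin{claim}
$\mathcal F$ satisfies \textup{(F1)} and \textup{(F2)} of Lemma~\ref{gluing}.
\end{claim}
\begin{proof}
Given $p,q\in G_\nu$, pick $r\in G_\nu$ with $r\le p,q$. Both inequalities are witnessed by one finite set $c\s\mathcal R\cap\lambda$. If $c\s\mu_i$, then $c$ cuts no cell with row at least $\mu_i$, and so $r\le_{\mu_i}p,q$. This gives (F1).

For (F2), let $H$ be $\TT_{\mu_0}$-generic over $N[Y]$. By Lemma~\ref{closure}(1), $N[H]$ is a $\mu_0$-closed extension of $V[G_{\mu_0}]$. So $\LL(\nu,\tau)^N$ is $\mu_0$-closed in $N[H]$, and every $\rho$-sequence of ordinals in $N[H][Y]$ lies in $V[G_{\mu_0}]$. Thus $\TT_{\mu_0}$ adds no $\rho$-sequences of ordinals over $N[Y]$.

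Given $\TT_{\mu_i}$-names $\dot\xi_i$ for ordinals, regard them as $\TT_{\mu_0}$-names by means of the identity projections. Some $p\in\TT_{\mu_0}$ decides the whole sequence. Then $p$ decides each $\dot\xi_i$ in $\TT_{\mu_i}$ as well. Indeed, if some $q\le_{\mu_i}p$ forced a different value, then so would some $q'\le_{\mu_0}p$ with $q'\le_{\mu_i}q$.
\end{proof}

Apply Lemma~\ref{gluing} with $\mathbb B_i:=\TT_{\mu_i}$ and $\kappa_i:=\mu_i^*$, using Claim~\ref{measures}. The choice $\theta_i:=\nu$ gives $\transfer(\lambda^+)$, and the choice $\theta_i:=\mu_i^*$ gives $\transfer(\lambda)$.
\end{proof}

\subsection{Summing up}

\begin{theorem}\label{summary}
The model $W$ satisfies $\zfc+\gch$, has no inaccessible cardinals, and satisfies $\transfer(\kappa)$ for every uncountable cardinal $\kappa$.
\end{theorem}
\begin{proof}
Combine Corollary~\ref{cardinals} with Lemmas \ref{finalregular} and \ref{finalsingular}.
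\end{proof}

\begin{proof}[Proof of the Main Theorem]
Work in $W$. Clauses (1)--(3) follow from Theorem~\ref{summary} and Lemma~\ref{reduction}. Clauses (4) and (5) follow from Clause~(1) and Lemma~\ref{graphs}. For Clause~(6), we may assume that $\mu<\kappa$. By Lemma~\ref{hajnal}, all subgraphs of $\mathcal G$ of size less than $\kappa$ have chromatic number at most $\mu$, so $\kappa=\chr(\mathcal G)\le\mu^+$ by Clause~(4).
\end{proof}

\section{Concluding remarks}\label{concluding}

The huge cardinal was used only in Lemma~\ref{chain}. The construction needs just an inaccessible with a cofinal subset any two members of which are related by $\Rightarrow$. We do not know the exact consistency strength of Clause~(1).

If the number of colors is a singular cardinal $\lambda$, then Clause~(4), applied to $\lambda^+$, bounds the chromatic number by $\lambda^{++}$, and by $\lambda^+$ unless $\lambda^+\in\tr(\kappa)$. We do not know whether the bound $\lambda^+$ can hold throughout. The first case is a graph of size $\aleph_{\omega+2}$ whose smaller subgraphs have chromatic number at most $\aleph_\omega$.

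Finally, Proposition~\ref{optimal2} shows that some ultrapower must be large at the first inaccessible, but it does not identify which one. Is it consistent that an inaccessible cardinal exists and every infinite cardinal $\kappa$ carries a uniform ultrafilter $U$ with $|\omega^\kappa/U|\le\aleph_1$?

\end{document}
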